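\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\wt}{wt}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sM}{\mathsf M}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bm}{\mathbf m}
\newcommand{\fP}{\mathfrak P}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
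\numberwithin{equation}{section}

\begin{document}
\title{Exceptional symmetry in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Seiberg predicted that five-dimensional $Sp(N)$ gauge theory with one antisymmetric and $n\le 7$ fundamental hypermultiplets has a hidden $E_{n+1}$ symmetry. We prove this for the Nekrasov partition function in every rank $N$, to all orders in the instanton number, and for arbitrary masses and equivariant parameters. For $n\ge 8$ we obtain invariance under a Kac--Moody Weyl group.

The proof identifies orthogonal ADHM integrals on $\C^4$ with a count of one-dimensional sheaves on $\PP^1\times\PP^1$ over a finite field. Two equivariant parameters come from the Frobenius eigenvalues of an anticanonical elliptic curve, and the hidden reflection exchanges the two rulings.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Counting lines}

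Blowing up five general points of $\PP^1\times\PP^1$ gives a cubic surface. Sorted by their degree over the first factor, its lines are counted by
\[
27=10+16+1.
\]
This decomposition displays only the Weyl group of $D_5$. The Weyl group of $E_6$ appears when one adds the reflection exchanging the two factors.

A similar phenomenon is expected in gauge theory, with the instanton number in the role of the degree. There the extra reflection is hard to see, because instantons are counted one degree at a time.

\subsection{Seiberg's theories}

Consider five-dimensional $Sp(N)$ gauge theory with one antisymmetric and $n$ fundamental hypermultiplets. Seiberg \cite{Sei} argued that for $n\le7$ its visible symmetry $SO(2n)\times U(1)$ is enhanced to $E_{n+1}$; see also \cite{IMS}. Its instantons are counted by integrals over orthogonal groups \cite{NS,KKL,HKKP}, which we now recall.

Let $t_1,\dots,t_4$ be the equivariant parameters, $x_1,\dots,x_N$ the Coulomb parameters, and $y_1,\dots,y_n$ the masses. Put
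\[
\tau=(t_1t_2)^{\frac12},\quad \mathsf s=t_1+t_2+t_3,\quad \bx=\sum_ix_i,\quad \by=\sum_ly_l.
\]
A bar denotes the dual character. We write $\Exp$ for the plethystic exponential, so that $\Exp(\mathsf a-\mathsf b)=\det(1-\mathsf b)/\det(1-\mathsf a)$. Let $V$ be the standard representation of $O(k)$. Using the Haar probability measure, define
\begin{align}
\nu_k(f)&=t_4^{-\binom k2}\int_{O(k)}f\cdot\Exp\big((\mathsf s+t_4)S^2V-\mathsf st_4\Lambda^2V\big),\label{nu}\\
Z_{N,k}&=t_4^{-Nk}\,\nu_k\Big(\Exp\big(\tau(1-t_4)(\bx+\bar\bx)V-\by V\big)\Big).\label{ZNk}
\end{align}
These integrals converge for $|t_i|<1$ and $|\tau x_i^{\pm1}|<1$. They are Molien series, hence rational functions. By Proposition \ref{nilp} they have no pole along
\begin{equation}\label{CY}
t_1t_2t_3t_4=1,
\end{equation}
and we restrict them to this locus. The antisymmetric hypermultiplet then has mass parameter $\tau t_3$.

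Set $\sM=(1-t_1)(1-t_2)$, $\sD=\prod_{i=1}^4(1-t_i)$, and $Z_N=\sum_k(-Q)^kZ_{N,k}$. The \emph{Nekrasov partition function} is
\begin{equation}\label{Nek}
\mathsf Z_{N,n}=\Exp\bigg(\frac{\tau\bx(\by+\bar\by)+\tau^2(t_3+t_4)e_2[\bx]-(1+\tau^2)h_2[\bx]}{\sM}\bigg)\frac{Z_N}{Z_0}.
\end{equation}
The first factor is the perturbative part, without the terms that involve only the $t_i$ and the ratios $x_i/x_j$. As in \cite{HKKP}, dividing by $Z_0$ removes the states that decouple from the gauge theory.

Rescale all $x_i$ by a common small factor and expand:
\begin{equation}\label{expand}
\mathsf Z_{N,n}=\sum_{a,\mu,d}c_{a,\mu,d}(x)\,Q^ay^\mu.
\end{equation}
Here $c_{a,\mu,d}$ is a rational function, homogeneous of degree $d$ in $x$. Consider the substitutions
\begin{align*}
s_0&\colon(Q,y_l,x_i)\mapsto(Q^{-1},Q^{\frac12}y_l,Q^{\frac12}x_i),\\
s_1&\colon(Q,y_1,y_2)\mapsto(Qy_1y_2,\,y_2^{-1},\,y_1^{-1})\qquad(\text{if }n\ge2),\\
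s_l&\colon y_{l-1}\leftrightarrow y_l\qquad(2\le l\le n).
\end{align*}
They are the reflections in the simple roots $Q$, $y_1y_2$, $y_l/y_{l-1}$ of $E_{n+1}$. All of them except $s_0$ are visible symmetries.

\begin{theorem}[Seiberg's enhancement]\label{main}
For all $N,n\ge0$, the series \eqref{expand} is invariant under the Weyl group of $E_{n+1}$.

If $n\le7$, then only degrees $d\ge0$ occur, each with finitely many terms. Thus, in the invariant coordinates
\[
\tilde x_i=\big(Q\sqrt{y_1\cdots y_n}\big)^{\frac2{8-n}}x_i,
\]
each homogeneous part of $\mathsf Z_{N,n}$ is a finite combination of characters of $E_{n+1}$.
\end{theorem}

\begin{remark}
This form of the prediction is due to Mitev--Pomoni--Taki--Yagi \cite{MPTY}, who studied it for $N=1$. For $N=2$, Cheng--Kim \cite{CK} found the enhancement at low orders for small numbers of flavours. Earlier evidence came from the superconformal index, computed to finite order in \cite{KKL,HKKP}. We are not aware of a previous proof for any $N\ge2$. Our result concerns the partition function, and we make no claim about the index.

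For $n=8$ the theorem gives affine $E_8$ symmetry of the rank $N$ E-string partition function in its five-dimensional description. For $n=0$ the discrete theta angle in \eqref{ZNk} is zero.
\end{remark}

\subsection{Rank one}

When $N=1$ and $n$ is small, the theory also has a toric description. There $s_0$ is fibre--base duality, which amounts to the independence of the refined topological vertex of its preferred direction \cite{MPTY}. Such independence theorems were proved by Arbesfeld \cite{Arb} and Fukuda--Ohkubo--Shiraishi \cite{FOS}. For $N\ge2$ the corresponding geometries are not toric \cite{CK}, and the partition function depends on a third equivariant parameter. We therefore work directly with the orthogonal integrals.

\subsection{Four dimensions}

The ADHM data consist of four symmetric matrices $\xi_1,\dots,\xi_4$ and a map $I\colon\C^{2N}\to V$. The commutators $[\xi_i,\xi_j]$, with the usual quadratic correction to $[\xi_1,\xi_2]$, together with $\xi_3I$ and $\xi_4I$, form an isotropic section of an orthogonal bundle. This is the setting of Oh--Thomas \cite{OT}. Kool--Rennemo \cite{KR} describe the resulting $K$-theory class by Clifford multiplication on a spin module, built from the maximal isotropic subspace $e_4\wedge\C^3\subset\Lambda^2\C^4$. We use their choice to write down \eqref{nu}.

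\begin{remark}
On the locus \eqref{CY} our integrand is that of \cite{HKKP}, whose contour treats all four $t_i$ as small. This requires extending the integrand away from \eqref{CY}, and our extension is the Koszul class of the equations $[\xi_i,\xi_4]=0$, $\xi_4I=0$.

The spin complex is this Koszul complex with a second differential added, which is equivariant only on \eqref{CY}. On the support of the Koszul homology, every invariant involving $\xi_4$ vanishes once $\xi_4$ is nilpotent. So the localized Euler characteristic exists on \eqref{CY}, and the spectral sequence shows that the second differential does not change it. Thus \eqref{ZNk} is the index of the full supercharge. The proofs below use only the definitions \eqref{nu} and \eqref{ZNk}.
\end{remark}

We deduce Theorem \ref{main} from a statement which involves neither $N$ nor $n$. For an alphabet $X$, define
\[
\mathcal Z(Q,X)=\sum_k(-Q)^k\nu_k\big(\Exp(XV)\big),\qquad
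\mathsf F(Q,X)=\Exp\Big(-\frac{h_2[X]}{\sD}\Big)\frac{\mathcal Z(Q,X)}{\mathcal Z(Q,0)}.
\]

\begin{theorem}\label{dual}
On the locus \eqref{CY} we have $\mathsf F=\sum_{a,b\ge0}Q^a\mathsf F_{a,b}[X]$, where $\mathsf F_{a,b}$ is a symmetric function of degree $2a+2b$, and
\[
\mathsf F_{a,b}=\mathsf F_{b,a}.
\]
\end{theorem}

\subsection{Outline}

Section \ref{tools} collects facts about local cohomology and the Hall algebra of an elliptic curve $E$. In Section \ref{local} we write $\nu_k$ as a sum over the Jordan types of $\xi_4$. In Section \ref{periods} we meet the same sum when pairing vector bundles pulled back along a double cover $E\to\PP^1$. Section \ref{global} reads this pairing as a count of sheaves on $\PP^1\times\PP^1$, which proves Theorem \ref{dual}. In Section \ref{limits} we let the Coulomb parameters tend to zero and prove Theorem \ref{main}.

Several ingredients have precedents. Expansions over nilpotent orbits of this kind appear in Kazhdan--Okounkov \cite{KO}. The link between Hall algebras of curves and commuting varieties is due to Schiffmann--Vasserot \cite{SV}. Our unfolding is Flicker's \cite{Fli}, and comparing a subbundle with its Galois conjugate is the method of Jacquet--Lapid--Rogawski \cite{JLR}. Schiffmann \cite{Sch} and Mellit \cite{Mel} obtained Nekrasov-type sums from point counts, and dividing a count of sheaves with a section by the count without one follows Bridgeland \cite{Bri}.

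\subsection{Conventions}

Our notation for symmetric functions is that of \cite{Mac}. A symmetric Laurent polynomial in $z_1,\dots,z_k$ is identified with a character of $U(k)$, with $V=\sum z_a$ and $\det=\prod z_a$. We set
\begin{align*}
\sA(V)&=(1+t_1t_2)S^2V-(t_1+t_2)\Lambda^2V,\\
\sB(V)&=(t_1+t_2)S^2V-(1+t_1t_2)\Lambda^2V,
\end{align*}
and, for $|t_1|,|t_2|<1$,
\[
\ell_k(f)=\int_{O(k)}f\cdot\Exp\big(\sB(V)+\Lambda^2V\big).
\]
Throughout, $v=t_4^{-1}$ and $[i]=1+v+\dots+v^{i-1}$.

\section{Tools}\label{tools}

This section contains a lemma for re-expanding Molien series, followed by the facts about Hall algebras that we need.

\subsection{Changing chambers}

Let $G$ be a reductive group and $T$ a torus. Let $R$ be a representation of $G\times T$ which is contracted by a one-parameter subgroup of $T$, and let $f$ be a virtual representation. The character $\chi$ of $(\C[R]\otimes f)^G$ is a rational function on $T$. Fix a cocharacter of $T$ and refer to its weights as degrees. Let $\mathcal S\subset R$ be the zero locus of the $G$-invariants of negative degree. The following argument is standard; compare \cite{Tel}.

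\begin{lemma}\label{chamber}
Suppose $\mathcal S$ is stratified by smooth invariant subvarieties $\mathcal S_\alpha$ with normal bundles $\mathcal N_\alpha$. Then the expansion of $\chi$ in increasing degree is
\[
\sum_\alpha(-1)^{\rk\mathcal N_\alpha}\chi\big(\mathcal S_\alpha,\ \mathrm{Sym}\,\mathcal N_\alpha\otimes\det\mathcal N_\alpha\otimes f\big)^G,
\]
provided that each term has finite-dimensional weight spaces.
\end{lemma}

\begin{proof}
Choose homogeneous generators of $\C[R]^G$. The module of covariants has a finite free resolution over the polynomial ring on these generators. For a free module, local cohomology along the generators of negative degree replaces each corresponding factor $(1-w)^{-1}$ by $-w^{-1}(1-w^{-1})^{-1}$. So the required expansion is the character of $R\Gamma_{\mathcal S}(R,\cO\otimes f)^G$. Now filter by the strata and by the order of the pole along each stratum.
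\end{proof}

\subsection{Hall algebras}\label{hall}

Let $E$ be an elliptic curve over $\mathbb F_q$, with $q$ odd. Whenever $E$ is present, $t_1$ and $t_2$ are the inverses of its Frobenius eigenvalues. Then $t_1t_2=q^{-1}$ and $|t_i|=q^{-1/2}$, and we put
\[
\zeta(s):=\zeta_E(s/q)=\Exp(\sM s).
\]

The Hall algebra of $E$ has a basis $[\mathcal F]$ indexed by coherent sheaves. It carries the bilinear form $\langle[\mathcal F],[\mathcal G]\rangle=\#\mathrm{Isom}(\mathcal F,\mathcal G)$ and the product
\[
[\mathcal F']*[\mathcal F'']=q^{-\chi(\mathcal F'',\mathcal F')/2}\mathop{\mathrm{avg}}_{\epsilon\in\Ext^1(\mathcal F'',\mathcal F')}[\mathcal F_\epsilon].
\]
Equivalently,
\begin{equation}\label{conv}
\langle a*b,[\mathcal F]\rangle=\sum_{\cW\subset\mathcal F}q^{\chi(\mathcal F/\cW,\cW)/2}\langle a,[\cW]\rangle\,\langle b,[\mathcal F/\cW]\rangle.
\end{equation}
We allow infinite sums of basis elements. In every pairing below, one side has slopes bounded from below, so the pairing is a finite sum in each rank and degree.

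Let $\mathbf 1_j=\sum_{\deg\mathcal L=j}[\mathcal L]/(q-1)$, summed over line bundles, and let $\cU$ be the subalgebra generated by these elements. The \emph{transform} of a combination $a$ of vector bundles of rank $k$ is
\[
\hat a(z)=\prod_{i<i'}\zeta(z_{i'}/z_i)\sum_{j\in\mathbb Z^k}\langle a,\mathbf 1_{j_1}*\dots*\mathbf 1_{j_k}\rangle\,z^j.
\]
The sum is a pairing with an Eisenstein series. We use four known facts.

\smallskip\noindent\textbf{(H1) Constant terms} \cite{Kap,SV,KSV}.
If $a$ is finite, $\hat a$ is a symmetric rational function. We have $\hat{\mathbf 1}_j=\sM z^j/(1-t_1t_2)$ and
\[
\widehat{a*b}=\sum_{z=z'\sqcup z''}\hat a(z')\,\hat b(z'')\prod_{i,i'}\zeta(z''_{i'}/z'_i).
\]

\smallskip\noindent\textbf{(H2) Hecke operators} \cite{Kap}, \cite[Ch.~V]{Mac}.
Let $c=\prod_\fP c_\fP$ be a function on torsion sheaves, where $c_\fP$ depends on the type $\lambda$ of the sheaf at the closed point $\fP$. For $\cW$ of rank $k$ put
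\[
H_c[\cW]=\sum_{\cW'\supset\cW}q^{-k\deg(\cW'/\cW)/2}\,c(\cW'/\cW)\,[\cW'],
\]
summed over bundles $\cW'$ with $\cW'/\cW$ torsion. Then $H_c$ preserves $\cU$ and multiplies transforms by
\[
\hat c(z)=\prod_\fP\sum_\lambda c_\fP(\lambda)\,q_\fP^{-|\lambda|/2-n(\lambda)}P_\lambda(z^{\deg\fP};q_\fP^{-1}).
\]
Its adjoint $H_c^*$ preserves $\cU$ and multiplies transforms by $\hat c(z^{-1})$.

\smallskip\noindent\textbf{(H3) Whittaker coefficients} \cite{CS,Sha}.
Fix a non-zero differential on $E$ and a non-trivial character $\psi$ of $\mathbb F_q$. By Serre duality, a map $s\colon\mathcal L\to\cW$ is a linear form on $\Ext^1(\cW,\mathcal L)$. Let $[\mathcal L]*_s[\cW]$ be the product in which the average is weighted by $\psi(s(\epsilon))$. For divisors $D_1\le\dots\le D_r$ define
\[
P(D_1)=[\cO(D_1)],\qquad P(D_1,\dots,D_r)=[\cO(D_1)]*_sP(D_2,\dots,D_r),
\]
where $s$ is the inclusion of $\cO(D_1)$ into the subbundle $\cO(D_2)$. The transform of $P(D_1,\dots,D_r)$ is $\prod_\fP s_{\lambda(\fP)}(z^{\deg\fP})$, where $\lambda(\fP)$ lists the multiplicities of $\fP$ in $D_r,\dots,D_1$.

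\smallskip\noindent\textbf{(H4) Tensor decomposition} \cite{BS,Fra}, \cite[\S3.5]{KSV}.
Let $\cU^+$ be generated by $\cU$ and the characteristic functions of torsion sheaves of each degree. The Hall algebra is the tensor product of $\cU^+$ and a subalgebra $\cU'$ which commutes with it. The decomposition is induced by an orthogonal splitting of the primitive elements in the commutative Hall algebra of semistable sheaves of each slope. In particular it respects Harder--Narasimhan types and the bilinear form. The orthogonal projection $\pr$ onto $\cU^+$ is an algebra map, and it sends vector bundles into $\cU$.

\smallskip
We record one consequence. For a line bundle $\mathcal L$, the element
\[
T_{\mathcal L}=\sum_mq^{m(m+1)/2}\frac{[\mathcal L^{\oplus m}]}{|GL_m(\mathbb F_q)|}
\]
is, after rescaling by rank, the sum of the elementary symmetric functions in a classical Hall algebra \cite[III.3]{Mac}. So it is the exponential of a sum of primitive elements, and
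\begin{equation}\label{split}
T_{\mathcal L}=\pr(T_{\mathcal L})*T'_{\mathcal L}\quad\text{with }T'_{\mathcal L}\in\cU'.
\end{equation}

\begin{lemma}\label{wf}
For every symmetric Laurent polynomial $f$ in $k$ variables there is a unique $w(f)\in\cU$ with transform $f$. It has the following properties.
\begin{enumerate}
\item If $f\det^p$ is a polynomial, then $w(f)$ is supported on bundles all of whose slopes are at least $-p$.
\item $\langle w(f),w(g)\rangle=\int_{U(k)}f\bar g\,\Exp\big((t_1+t_2-t_1t_2)V\bar V\big)$.
\item If $f(z',z'')/\prod\zeta(z''_{i'}/z'_i)=\sum_\alpha f'_\alpha(z')f''_\alpha(z'')$, then
\[
\langle w(f),a*b\rangle=\sum_\alpha\langle w(f'_\alpha),a\rangle\,\langle w(f''_\alpha),b\rangle.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
An element of $\cU$ with zero transform is orthogonal to $\cU$, hence zero. For existence and (1), apply $\pr$ to $P(D_1,\dots,D_k)$ with the $D_i$ supported at the origin of $E$. This gives all Schur functions.

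For (2), we may replace $w(f)$ by $\mathbf 1_{j_1}*\dots*\mathbf 1_{j_k}$ and $f$ by its transform. The left side is then the coefficient of $z^j$ in $g/\prod_{i<i'}\zeta(z_{i'}/z_i)$. Since $1/\zeta$ is regular on the closed unit disc, this is an integral over the unit torus. Symmetrizing the integrand and using (H1) gives the right side.

In (3), both sides depend only on $\pr a$ and $\pr b$. For products of the $\mathbf 1_j$ the identity is the definition of the transform.
\end{proof}

For variables $u_1,\dots,u_r$ and a torsion sheaf $\theta$, let
\[
\phi(\theta)=\sum_{0=\theta_0\subset\dots\subset\theta_r=\theta}\ \prod_i(q^{-\frac12}u_i)^{\deg\theta_i/\theta_{i-1}}.
\]
In Sections \ref{tools}, \ref{periods} and \ref{global} we take $X=\sM\sum u_i$ and $H=H_\phi$. Then $\hat\phi=\prod_{i,a}\zeta(u_iz_a)=\Exp(XV)$.

Viewed in the Hall algebra, $\phi$ lies in $\cU^+$, and \eqref{conv} gives $a*\phi=\phi*H(a)$. Therefore $H$ is an algebra automorphism which fixes the vector bundles in $\cU'$. Dualizing bundles shows that $H^*$ is multiplicative too. Finally, $\phi$ is a product of group-like elements, so Green's theorem \cite{Gre} gives
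\begin{equation}\label{green}
\mathop{\mathrm{avg}}_{\epsilon\in\Ext^1(\theta'',\theta')}\phi(\theta_\epsilon)=\phi(\theta')\phi(\theta'').
\end{equation}

\subsection{Littlewood identities}

Fix a double cover $\pi\colon E\to\PP^1$ with involution $\sigma$. For a torsion sheaf $\eta$ on $\PP^1$ put $c(\pi^*\eta)=|\Aut\pi^*\eta|/|\Aut\eta|$. Let $c$ vanish on all other torsion sheaves.

\begin{lemma}\label{little}
We have
\begin{enumerate}
\item $\hat c=\Exp(\sB(V)+q\sA(V))$.
\item The sum of the transforms of $P(\pi^*D_1,\dots,\pi^*D_r)$, over all divisors $0\le D_1\le\dots\le D_r$ on $\PP^1$, is $\Exp(q\sA(V))$.
\item $\sum_\eta\phi(\pi^*\eta)/|\Aut\eta|=\Exp\big(h_2[X]/((q-1)\sM)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak p$ be a closed point of $\PP^1$, and put $s=q_{\mathfrak p}^{-1}$ and $w=z^{\deg\mathfrak p}$. A module of type $\lambda$ at $\mathfrak p$ has $s^{-|\lambda|-2n(\lambda)}b_\lambda(s)$ automorphisms. So the local factor of $\hat c$ is
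\[
\sum_\lambda b_\lambda(s)P_\lambda(w;s)^2,\qquad
\sum_\lambda\frac{b_\lambda(s^2)}{b_\lambda(s)}P_\lambda(w^2;s^2),\qquad
\sum_\lambda P_{2\lambda}(w;s),
\]
according as $\mathfrak p$ is split, inert or ramified. These sums are evaluated by the Cauchy identity, Kawanaka's identity \cite{Kaw} and Macdonald's identity for even partitions; all three are stated in \cite{War}. With $\varepsilon=1,-1,0$ respectively, the result is
\[
\prod_a\frac{1-\varepsilon sw_a^2}{1-w_a^2}\ \prod_{a<b}\prod_{\fP\mid\mathfrak p}\frac{1-q_\fP^{-1}(z_az_b)^{\deg\fP}}{1-(z_az_b)^{\deg\fP}}.
\]
The product over $\mathfrak p$ is
\[
\Exp\Big((1+q+t_1+t_2)\sum_az_a^2+(q-1)\sM\sum_{a<b}z_az_b\Big),
\]
which is (1). The same three identities with Hall--Littlewood parameter $0$ give $\prod_a\zeta_{\PP^1}(z_a^2)\prod_{a<b}\zeta_E(z_az_b)$, which is (2).

Flags in a torsion module are counted by the modified Hall--Littlewood function \cite[Ch.~III]{Mac}. Dividing by the number of automorphisms, the local factor of $\phi(\theta)/|\Aut\theta|$ becomes $q_\fP^{-|\lambda|/2-n(\lambda)}P_\lambda(z^{\deg\fP};q_\fP^{-1})$ at the alphabet $z=\{u_iq^{-j}\}_{j\ge1}$. Hence the sum in (3) is $\hat c$ at $V=\sum u_i/(q-1)$. It remains to note that
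\[
\sB(V)+q\sA(V)=\frac{h_2[(q-1)\sM V]}{(q-1)\sM}.\qedhere
\]
\end{proof}

\section{Local}\label{local}

In this section we continue $\nu_k$ to the region $|t_4|>1$, which contains the locus \eqref{CY}.

Let $\bm=(m_1,m_2,\dots)$ satisfy $\sum im_i=k$, and let $V_i$ be the standard representation of $O(m_i)$. Define
\begin{align*}
V_\bm&=\sum_iv^{-\frac{i-1}2}[i]\,V_i,\\
\mathsf e_\bm&=\sum_i\big(t_3[i]\sA(V_i)+v[i-1]\sB(V_i)\big)-\sM(1-t_3)\sum_{i<j}v^{\frac{j-i}2}[i]\,V_iV_j.
\end{align*}

\begin{proposition}\label{nilp}
The functions $Z_{N,k}$, and $\nu_k(f)$ for any virtual character $f$, have no pole along \eqref{CY}. On that locus, for $0<|t_1|,|t_2|,|t_3|<1$, we have
\begin{equation}\label{jordan}
\nu_k(f)=(-v)^k\sum_\bm v^{\sum i(i-1)m_i}\Big(\bigotimes_i\ell_{m_i}\Big)\big(f(V_\bm)\Exp(\mathsf e_\bm)\big).
\end{equation}
\end{proposition}

\begin{proof}
Keep the four parameters independent at first. Expand the integrand in $t_1,t_2,t_3$, and in $\tau x_i^{\pm1}$ if these are present. Each coefficient is a Molien series for the single matrix $\xi_4\in S^2V$. We expand it in $v$ using Lemma \ref{chamber}, where $\mathcal S$ is the nilpotent cone.

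The $O(k)$-orbits in this cone are indexed by $\bm$. On the orbit $\bm$ we have $V=\bigoplus V_i\otimes\C[\xi]/\xi^i$, with the residue pairing on the second factor. The stabilizer in $O(k)\times\C^*$ has Levi subgroup $\prod O(m_i)\times\C^*$, up to a double cover of $\C^*$, and $V$ has character $V_\bm$. Put
\[
\mathsf p=\sum_i[i]S^2V_i+\sum_{i<j}v^{\frac{j-i}2}[i]V_iV_j,\qquad
\mathsf k=\sum_i[i]\Lambda^2V_i+\sum_{i<j}v^{\frac{j-i}2}[i]V_iV_j.
\]
These are the characters of the symmetric and skew-symmetric parts of the centralizer of $\xi_4$, and
\begin{equation}\label{CG}
S^2V_\bm-t_4\Lambda^2V_\bm=\mathsf p-t_4\bar{\mathsf k}.
\end{equation}
The conormal space of the orbit has character $t_4\bar{\mathsf p}$. The dual of the nilradical of the stabilizer has character $\mathsf k_+=\mathsf k-\sum\Lambda^2V_i$. Cohomology on the orbit is cohomology of the stabilizer, so Lemma \ref{chamber} gives
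\begin{equation}\label{orbits}
\nu_k(f)=t_4^{-\binom k2}\sum_\bm\int_{\prod O(m_i)}f(V_\bm)\,\Exp\big(t_4\bar{\mathsf p}-\mathsf k_++\mathsf s(\mathsf p-t_4\bar{\mathsf k})\big).
\end{equation}

The denominators here come from $t_4\bar{\mathsf p}$ and $\mathsf s\mathsf p$. So the right side converges and is holomorphic for $|t_1|,|t_2|,|t_3|<1<|t_4|$. The insertion in \eqref{ZNk} causes no difficulty when $|\tau x_i^{\pm1}|<1$, because
\[
(1-t_4)V_\bm=\sum_i\big(v^{\frac{i-1}2}-t_4^{\frac{i+1}2}\big)V_i.
\]
This proves the first claim.

Now impose \eqref{CY}. Use $1-w=-w(1-w^{-1})$ to replace $t_4\bar{\mathsf p}$ by $v\mathsf p$, and $\mathsf st_4\bar{\mathsf k}$ by $(t_1t_2+t_1t_3+t_2t_3)\mathsf k$. The exponent in \eqref{orbits} becomes $\mathsf e_\bm+\sum_i(\sB(V_i)+\Lambda^2V_i)$. Since $\dim\mathsf p-\dim\mathsf k=k$, the prefactor becomes
\[
(-1)^kv^{\binom k2+\dim\mathsf p-2\dim\mathsf k}\det\mathsf p\,(\det\mathsf k)^{-3}.
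\]
Taking determinants in \eqref{CG} gives $v^{\binom k2}=v^{\dim\mathsf k}\det\mathsf p\det\mathsf k$. Hence the prefactor is $(-v)^k(\det\mathsf p/\det\mathsf k)^2=(-v)^kv^{\sum i(i-1)m_i}$.
\end{proof}

\section{Periods}\label{periods}

We now recover \eqref{jordan} from the Hall algebra of $E$. The main objects are
\[
\cK=\sum_\cV q^{\binom{\rk\cV+1}2}\frac{[\pi^*\cV]}{|\Aut\cV|},\qquad
\Phi=\sum_\cV q^{\binom{\rk\cV+1}2+h^0(\cV)}\frac{[\pi^*\cV]}{|\Aut\cV|},
\]
where $\cV$ runs over vector bundles on $\PP^1$. We will often use
\begin{equation}\label{euler}
\chi(\cV,\cV')=\rk\cV\rk\cV'+\tfrac12\chi(\pi^*\cV,\pi^*\cV').
\end{equation}
Since every $\cV$ splits, $\cK$ is the product of the $T_{\pi^*\cO(j)}$ in decreasing order of $j$. The same holds for $\Phi$ after rescaling each factor by rank.

\subsection{Unfolding}

\begin{proposition}\label{unfold}
We have $\Phi=\Xi*\cK$, where the rank $r$ part of $\Xi$ is
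\[
\Xi_r=q^r\sum_{0\le D_1\le\dots\le D_r}P(\pi^*D_1,\dots,\pi^*D_r).
\]
In particular $\hat\Xi_r=q^r\Exp(q\sA(V))$.
\end{proposition}

\begin{proof}
Write $\Phi$ as a sum over pairs $(\cV,s)$ with $s\in H^0(\cV)$. The terms with $s=0$ give $\cK$. A non-zero section generates a subbundle $\cO(D_1)$, for a unique effective divisor $D_1$. Let $\cV_1$ be the quotient. For fixed $D_1$ and $\cV_1$ we must average $[\pi^*\cV]$ over the subspace
\[
\Ext^1(\cV_1,\cO(D_1))\subset\Ext^1(\pi^*\cV_1,\pi^*\cO(D_1)).
\]
The differential on $E$ spans the kernel of the trace $\pi_*\omega_E\to\omega_{\PP^1}$. So the annihilator of this subspace is $\Hom(\cO(D_1),\cV_1)$. Fourier inversion and \eqref{euler} give
\[
\Phi=\cK+q\sum_{D_1\ge0}\ \sum_{\cV_1}\ \sum_{s_1\colon\cO(D_1)\to\cV_1}\frac{q^{\binom{\rk\cV_1+1}2}}{|\Aut\cV_1|}\,[\pi^*\cO(D_1)]*_{s_1}[\pi^*\cV_1].
\]
The terms with $s_1=0$ give $\Xi_1*\cK$. Otherwise $s_1$ generates a subbundle $\cO(D_2)$ with $D_2\ge D_1$, and we repeat the argument for $(\cV_1,s_1)$. The terms for which $s_r$ is the first map to vanish give $\Xi_r*\cK$. The last claim is Lemma \ref{little}(2).
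\end{proof}

\subsection{Orthogonal integrals}

\begin{proposition}\label{period}
For every symmetric Laurent polynomial $f$ in $k$ variables, $\langle w(f),\cK\rangle=\ell_k(f)$.
\end{proposition}

\begin{proof}
Write $\kappa(f)$ for the left side. It does not change when $f$ is multiplied by $\det^2$, since this twists $w(f)$ by $\pi^*\cO(1)$. Both sides vanish in odd degree, so let $f$ have degree $2d$. We use induction on $k$.

For $j\gg0$, any $\cV$ whose pullback lies in the support of $w(f\det^{2j})$ has $h^0(\cV)=k+d+kj$. By Proposition \ref{unfold} and Lemma \ref{wf}(3),
\begin{equation}\label{asym}
q^{k+d+kj}\kappa(f)=\sum_{r=0}^k\sum_\alpha\big\langle w(f'_\alpha\det\nolimits^{2j}),\Xi_r\big\rangle\,\kappa(f''_\alpha).
\end{equation}
Here $f'_\alpha$ has $r$ variables, and we take it to be a monomial symmetric function.

Let $g$ have $r$ variables and degree $2d'$. Lemma \ref{wf}(2) gives $\langle w(g\det^{2j}),\Xi_r\rangle=q^{r+d'+rj}I_j(g)$, where
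\begin{align*}
I_j(g)&=\int_{U(r)}g\,\Omega\,\det\nolimits^{2j}\Exp(S^2\bar V),\\
\Omega&=\Exp\big((t_1+t_2-t_1t_2)V\bar V+\sA(\bar V)-S^2\bar V\big),
\end{align*}
and $\Exp(S^2\bar V)$ is understood as the formal sum $\sum_\lambda\bar s_{2\lambda}$. Thus $I_j(g)$ adds up the coefficients in $g\Omega$ of the irreducible characters whose highest weight is even and at least $-2j$.

The Fourier series of $\Omega$ converges absolutely. Hence $|I_j(g)|\le C\|g\|$ uniformly in $j$, where $\|g\|$ is the $\ell^1$-norm of the coefficients. An irreducible representation of $U(r)$ has an $O(r)$-invariant line exactly when its highest weight is even, and otherwise has no invariants. Therefore
\[
\lim_{j\to\infty}I_j(g)=\int_{O(r)}g\,\Omega=\ell_r(g).
\]

The degrees of the $f'_\alpha$ are bounded above. Also $\sum_\alpha\|f'_\alpha\|\|f''_\alpha\|<\infty$, because the series of $1/\zeta$ converges absolutely on the unit circle. For $0<r<k$, induction gives $|\kappa(f''_\alpha)|\le C\|f''_\alpha\|$. So each term of \eqref{asym} with $r<k$ is $O(q^{rj})$. Divide by $q^{k+d+kj}$ and let $j\to\infty$.
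\end{proof}

\subsection{Reflection}

For a symmetric function $f$ of $r$ variables, let $\mathcal Rf$ be the sum over $m+l=r$ of the following series in $l$ variables, whose sum is denoted by $\mathsf z$:
\[
q^l\det(\mathsf z)^4\,\Exp\big(\sB(\mathsf z)+q\sA(\mathsf z)\big)\ \ell_m\big(f(V+\mathsf z)\Exp(-\sM V\mathsf z)\big).
\]

Fix a line bundle $L$ of degree $2$ on $E$. For $p\ge0$, define $\cK_p$ by restricting the sum for $\cK$ to those $\cV$ whose summands all have degree at least $-p$, and then twisting by $L^{-1}$.

\begin{proposition}\label{reflect}
For every $b$ we have
\[
\langle w(f)*b,\cK\rangle=\langle w(\mathcal Rf)*\cK,b\rangle.
\]
If $f\det^p$ is a power series, the same holds with $\cK_p$ in place of $\cK$ on both sides.
\end{proposition}

\begin{proof}
By \eqref{conv}, the left side is a sum over subbundles $\cW\subset\pi^*\cV$. The generic fibres of $\cW\cap\sigma^*\cW$ and $\cW+\sigma^*\cW$ descend to $\PP^1$ and define subbundles $\cV_1\subset\cV_2\subset\cV$. Put
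\[
\cV_0=\cV_2/\cV_1,\qquad\cV_3=\cV/\cV_2,\qquad\cW_0=\cW/\pi^*\cV_1,\qquad\cW_0'=\pi^*\cV_0/\cW_0.
\]
If $\cW_0$ has rank $l$, then $\cV_0$ has rank $2l$, and $\pi^*\cV_0$ is generically $\cW_0\oplus\sigma^*\cW_0$.

The left adjoint of $\pi^*$ is $\pi_!=\pi_*(-\otimes\omega_\pi)$, where $\omega_\pi=\pi^*\cO(2)$. The adjoint maps $\pi_!\cW_0\to\cV_0\to\pi_*\cW_0'$ are injective with torsion cokernels. They induce surjections
\begin{align*}
\Ext^1(\cV_0,\cV_1)&\to\Ext^1(\cW_0,\pi^*\cV_1),\\
\Ext^1(\cV_3,\cV_0)&\to\Ext^1(\pi^*\cV_3,\cW_0').
\end{align*}
Fix $\cV_1$, $\cV_3$ and the pair $(\cV_0,\cW_0)$. The possible $\cV$ have total mass $q^{-\chi(\cV_0,\cV_1)-\chi(\cV_3,\cV_0)-\chi(\cV_3,\cV_1)}$, and their two extension classes are independent and uniformly distributed. By the surjections, the same is true of the extension classes of $\cW$ and $\pi^*\cV/\cW$. Collecting powers of $q$ by means of \eqref{euler}, we obtain
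\begin{equation}\label{cop}
\langle a*b,\cK\rangle=\sum_{(\cV_0,\cW_0)}\frac{q^{l(2l+1)+\chi(\cW_0',\cW_0)/2}}{|\Aut(\cV_0,\cW_0)|}\,\langle a,\cK*[\cW_0]\rangle\,\langle b,[\cW_0']*\cK\rangle.
\end{equation}

Next fix $\cW_0$ and put $\widetilde\cW=\sigma^*\cW_0\otimes\omega_\pi$. Then $\pi_!\cW_0=\pi_*\widetilde\cW$ and $\pi^*\pi_!\cW_0/\cW_0=\widetilde\cW$. The bundle $\cV_0$ is an extension of a torsion sheaf $\eta$ by $\pi_*\widetilde\cW$. Under the isomorphism
\[
\Ext^1(\eta,\pi_*\widetilde\cW)=\Ext^1(\pi^*\eta,\widetilde\cW),
\]
it corresponds to $\cW_0'$. The admissible classes are exactly those for which $\cW_0'$ is torsion free. So each modification $\cW'_0\supset\widetilde\cW$ occurs with weight $c(\cW'_0/\widetilde\cW)$. We have $\deg\cW_0'=\deg\cW_0+4l+2\deg\eta$, so the power of $q$ in \eqref{cop} is $q^{l-l\deg\eta}$. Therefore the sum over $\cV_0$ replaces $[\cW_0']$ by $q^lH_c[\widetilde\cW]$.

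Now take $a=w(f)$. By Lemma \ref{wf}(3) and Proposition \ref{period},
\[
\sum_{\cW_0}\frac{\langle w(f),\cK*[\cW_0]\rangle}{|\Aut\cW_0|}[\cW_0]=\sum_mw\Big(\ell_m\big(f(V+\mathsf z)\Exp(-\sM V\mathsf z)\big)\Big).
\]
The involution $\sigma^*$ fixes $\cU$, twisting by $\omega_\pi$ multiplies transforms by $\det^4$, and $\hat c$ is given by Lemma \ref{little}(1). This proves the first claim.

For the second, twisting by $L$ multiplies $f$ by $\det^2$, and this commutes with $\mathcal R$. It remains to deal with the truncation. By Lemma \ref{wf}(1), all slopes of $\cW$ are at least $-p$. Since $\cW$ and $\sigma^*\cW$ generate $\pi^*\cV_2$ generically, the summands of $\cV_2$ have degree at least $-p$. So $\cV$ satisfies the truncation condition if and only if $\cV_3$ does.
\end{proof}

\subsection{Iteration}

Let $J$ be the automorphism that multiplies a bundle of degree $d$ on $E$ by $v^{d/2}$. Writing $a_k$ for the rank $k$ part of $a$, define
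\[
\beta(a,b)=\sum_k(Qv/q)^k\,\langle Ja_k,Hb_k\rangle.
\]
We take $t_3=qv$, so that \eqref{CY} holds, and work with Laurent series in $v$.

\begin{proposition}\label{ratio}
There is a series $\gamma$ in $Q$ and $v$, independent of $u$, such that
\[
\beta(\Phi,\cK_p)=\gamma\cdot\mathcal Z(Q,X)\cdot\beta(\cK,\cK_p)
\]
modulo terms of degree greater than $p$ in $u$.
\end{proposition}

\begin{proof}
By \eqref{split}, each of $\Phi$, $\cK$, $\cK_p$ is the product of its projection and an element of $\cU'$. The form factorizes, and $H$ fixes the second factors. Moreover $\pr\Phi=w(\hat\Xi)*\pr\cK$. Hence $\beta(\Phi,\cK_p)$ and $\beta(w(\hat\Xi)*\cK,\cK_p)$ differ by a factor $\gamma$ independent of $u$. We compute the latter.

The operators $J$, $H$, $H^*$ are multiplicative. For $f$ in $r$ variables, Proposition \ref{reflect} therefore gives
\begin{align*}
\beta(w(f)*\cK,\cK_p)&=(Qv/q)^r\,\beta\big(\cK,\,w(\mathcal Rf')*\cK_p\big),\\
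\beta(\cK,w(f)*\cK_p)&=(Qv/q)^r\,\beta\big(w(\mathcal Rf'')*\cK,\,\cK_p\big),
\end{align*}
where
\[
f'=f(v^{\frac12}\mathsf z)\Exp(X\bar{\mathsf z}),\qquad f''=f(v^{\frac12}\mathsf z)\Exp(v^{\frac12}X\mathsf z).
\]
Start from $f=\hat\Xi$ and apply these two identities alternately. Negative powers of the variables come only from $\Exp(X\bar{\mathsf z})$. So the hypothesis of Proposition \ref{reflect} holds in degrees at most $p$ in $u$. Each step raises the order in $Q$ until no variables remain, and then we are left with a multiple of $\beta(\cK,\cK_p)$.

To find this multiple, let $V_i$ denote the $m_i$ variables integrated out in step $i$. After the rescaling in step $s\le i$, they appear as $v^{(i-s)/2}V_i$. They are present in $i$ steps, so the total power of $Qv/q$ is $k=\sum im_i$. The other factors are as follows.
\begin{itemize}
\item The powers of $q$ in $\hat\Xi$ and $\mathcal R$ multiply to $q^k$.
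\item The factors $\det^4$ give $\prod_i\prod_{s<i}v^{2(i-s)m_i}=v^{\sum i(i-1)m_i}$.
\item The terms containing $X$ give $v^{-(i-s)/2}XV_i$ for odd $s\le i$, and $v^{(i-s+1)/2}XV_i$ for even $s\le i$. Their sum is $XV_\bm$.
\item The terms of the exponent involving only $V_i$ add up to
\[
qv^i\sA+\sum_{s<i}v^{i-s}(\sB+q\sA)=t_3[i]\sA+v[i-1]\sB.
\]
\item For $i<j$, the cross terms of $\sA$ and $\sB$ are $\sM V_iV_j$ and $-\sM V_iV_j$. So $V_iV_j$ has coefficient
\[
\sM v^{\frac{j-i}2}\big(t_3v^{i-1}+(t_3-v)[i-1]-1\big)=-\sM(1-t_3)v^{\frac{j-i}2}[i].
\]
The three terms come from $\hat\Xi$, from the steps $s<i$, and from step $i$.
\end{itemize}
The last two items form $\mathsf e_\bm$. Comparison with \eqref{jordan} shows that the multiple is $\sum_k(-Q)^k\nu_k(\Exp(XV))$.
\end{proof}

\section{Global}\label{global}

In this section we interpret Proposition \ref{ratio} on the surface $S=\PP^1\times\PP^1$ and prove Theorem \ref{dual}.

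\subsection{Sheaves on the quadric}

Assume $|E(\mathbb F_q)|>1$. Two non-isomorphic line bundles of degree $2$ embed $E$ in $S$ as an anticanonical curve. Let $\pi$ be the first projection, as well as its restriction to $E$. Thus $\cO(1,0)=\pi^*\cO(1)$, and we take $L=\cO(0,1)|_E$.

We work in the abelian category of sheaves on $S$ whose support has dimension at most one and does not contain $E$. Let $F$ be pure of dimension one, or zero, with $\det F=\cO(b,a)$. Then $F|_E$ is torsion of degree $2a+2b$. Define
\[
\wt(F)=\frac{Q^aq^{-ab}\,\phi(F|_E)}{|\Aut F|},\qquad
C=\sum_F\wt(F)\,t_3^{h^0(F)}t_4^{h^1(F)},
\]
where the sum is over all such $F$, and $t_3,t_4$ are for the moment independent. Apart from the bookkeeping variable $Q$, this definition is symmetric in the two factors of $S$.

\begin{proposition}\label{count}
The coefficients of $C$ are rational functions of $t_3$ and $t_4$. Their restriction to $t_3t_4=q$ gives $C=\mathsf F(Q,X)$.
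\end{proposition}

The proof rests on the following multiplicativity.

\begin{lemma}\label{mult}
Let $\cT$ be a class of sheaves which is closed under quotients and extensions and contains the zero-dimensional sheaves. Let $F'\in\cT$ be pure, and let $F''$ have no non-zero subsheaf in $\cT$. Then the sum of $\wt(F)$ over all $F$ that are extensions of $F''$ by $F'$ is $\wt(F')\wt(F'')$.
\end{lemma}

\begin{proof}
The cokernel of $F'\to F'(E)$ is zero-dimensional, so $F'(E)\in\cT$. By Serre duality,
\[
\Ext^2(F'',F')=0=\Ext^2(F'',F'(-E)).
\]
The first vanishing gives $|\Ext^1(F'',F')|/|\Hom(F'',F')|=q^{a'b''+a''b'}$, which cancels the cross term in $q^{-ab}$. The second shows that $\Ext^1(F'',F')\to\Ext^1(F''|_E,F'|_E)$ is surjective. The subsheaf $F'\subset F$ is canonical, so the claim follows from \eqref{green}.
\end{proof}

We also use that $h^0$ and $h^1$ are additive in such an extension whenever $H^1(F')=0$ or $H^0(F'')=0$.

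\subsection{Fibres}

Call $F$ \emph{horizontal} if $R^1\pi_*F(0,-1)=0$ and $\pi_*F$ is torsion free. Let $C^{\mathrm{hor}}$ be the part of $C$ given by horizontal sheaves.

\begin{lemma}\label{vert}
We have
\[
C=C^{\mathrm{hor}}\cdot\Exp\bigg(\frac{(1-t_3t_4)\,h_2[X]}{(q-1)\,\sD}\bigg).
\]
\end{lemma}

\begin{proof}
A pure sheaf supported on fibres of $\pi$ has a Harder--Narasimhan filtration with factors $\pi^*\eta\otimes\cO(0,j)$, where $\eta$ is torsion on $\PP^1$. Indeed, the stable sheaves are the line bundles on fibres.

Apply Lemma \ref{mult} to the class defined by $R^1\pi_*F(0,-1)=0$, and then to its subclass of sheaves supported on fibres. This gives a canonical filtration of $F$ with three graded pieces. The subsheaf is supported on fibres and has all $j\ge0$. The middle piece is horizontal. The quotient is supported on fibres and has all $j\le-1$. Applying the lemma again splits the outer pieces according to $j$. Both $h^0$ and $h^1$ are additive at every stage.

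By Lemma \ref{little}(3), the slope $j$ contributes $\Exp(\rho_jh_2[X]/((q-1)\sM))$. Here $\rho_j=t_3^{j+1}$ for $j\ge-1$ and $\rho_j=t_4^{-j-1}$ for $j<-1$. Finally,
\[
\sum_j\rho_j=\frac{1-t_3t_4}{(1-t_3)(1-t_4)}.\qedhere
\]
\end{proof}

\subsection{Horizontal sheaves}

For horizontal $F$, the sheaves $\cV=\pi_*F$ and $\cV'=\pi_*F(0,-1)$ are bundles of rank $a$. There is a functorial resolution
\[
0\to\pi^*\cV'\otimes\cO(0,-1)\to\pi^*\cV\to F\to0.
\]
We have $h^i(F)=h^i(\cV)$ and $b=\deg\cV-\deg\cV'$. Since $R\pi_*\cO(-2,-1)=0$, restriction to $E$ is a bijection on maps $\pi^*\cV'\otimes\cO(0,-1)\to\pi^*\cV$. So horizontal sheaves correspond to injective maps $\pi^*\cV'\otimes L^{-1}\to\pi^*\cV$ on $E$, with cokernel $F|_E$.

Let $\cT_p$ be the class defined by $H^1(F(p-1,-1))=0$. A horizontal sheaf lies in $\cT_p$ exactly when the summands of $\cV'$ have degree at least $-p$. Let $C_p(t_3,t_4)$ be the part of $C^{\mathrm{hor}}$ given by these sheaves. In $\beta$, the powers of $q$ in rank $a$ combine to $q^{-a}q^{a(a+1)}q^{-a(a+b)}=q^{-ab}$, and $\chi(F)=a+\deg\cV$. Hence
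\begin{equation}\label{dict}
C_p(qv,v^{-1})=\beta(\Phi,\cK_p),\qquad C_p(v,v^{-1})=\beta(\cK,\cK_p).
\end{equation}

\begin{proof}[Proof of Proposition \ref{count}]
Fix a bound on the degree in $u$, and hence on $a+b$. Filter a horizontal sheaf by its maximal subsheaves in the classes $\cT_j$. The subsheaves and quotients are again horizontal. The $j$th graded piece lies in the set $\mathcal G_j$ of horizontal sheaves in $\cT_j$ having no non-zero subsheaf in $\cT_{j-1}$. We have $\mathcal G_j=\mathcal G_0\otimes\cO(-j,0)$.

Within our bound, $\mathcal G_0$ is finite. To see this, note that the summands of $\cV'$ have non-negative degree. A summand of large degree $i$ would give a subsheaf $\cO_\Sigma(i,1)$, for a curve $\Sigma$ of bounded class, and this subsheaf would lie in $\cT_{-1}$. So there are finitely many possibilities for $\cV'$, and therefore for $\cV$.

Put $\Gamma(Q;s)=\sum_{F\in\mathcal G_0}\wt(F)s^{\chi(F)}$. Non-zero horizontal sheaves have $a\ge1$, so $\Gamma=1+O(Q)$. Take $p$ large. Then $H^1$ vanishes on $\mathcal G_j$ for $j\le-p$, and $H^0$ vanishes on $\mathcal G_j$ for $j>p$. Lemma \ref{mult} gives
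\[
C_p=C^{\mathrm{mid}}\prod_{j\le-p}\Gamma(Qt_3^{-j};t_3),\qquad
C^{\mathrm{hor}}=C_p\prod_{j>p}\Gamma(Qt_4^j;t_4^{-1}),
\]
where $C^{\mathrm{mid}}$ is a finite sum. The logarithms of the two products are sums of geometric series. So the coefficients of $C^{\mathrm{hor}}$ are rational, with poles only where $t_3$ or $t_4$ is a root of unity.

The same lemma gives $C_p(v,v^{-1})=\prod_{j\le p}\Gamma(Qv^{-j};v)$. For $k\ge1$, the series $\sum_{j\le p}v^{-jk}$ and $\sum_{j>p}v^{-jk}$ are expansions of opposite rational functions. Therefore
\[
C^{\mathrm{hor}}(qv,v^{-1})=\frac{C_p(qv,v^{-1})}{C_p(v,v^{-1})}=\gamma\cdot\mathcal Z(Q,X),
\]
by \eqref{dict} and Proposition \ref{ratio}. At $u=0$ the left side is $1$, so $\gamma=\mathcal Z(Q,0)^{-1}$. At $t_3t_4=q$ the factor in Lemma \ref{vert} becomes $\Exp(-h_2[X]/\sD)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dual}]
Proposition \ref{count} identifies $Q^a\mathsf F_{a,b}[X]$ with the contribution of the sheaves with determinant $\cO(b,a)$. In particular only $a,b\ge0$ occur. The answer does not depend on the embedding of $E$. Composing the embedding with the exchange of the two factors gives $\mathsf F_{a,b}[X]=\mathsf F_{b,a}[X]$.

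The number of variables $u_i$ is arbitrary, and $t_1,t_2$ are not roots of unity. So this is an identity of symmetric functions. It holds for all $t_3$ whenever $(t_1,t_2)$ comes from an elliptic curve as above.

For each prime $q\ge5$, every integer of absolute value less than $2\sqrt q$ is the Frobenius trace of an elliptic curve over $\mathbb F_q$ \cite{Wat}. Each such curve has more than one rational point. The resulting pairs $(t_1,t_2)$ are Zariski dense, and the coefficients of $\mathsf F$ are rational functions which are regular at them by Proposition \ref{nilp}. The theorem follows.
\end{proof}

\section{Limits}\label{limits}

It remains to pass from $\mathsf F$ to $\mathsf Z_{N,n}$. As the $x_i$ tend to zero, poles cross the contour of integration. We show that their contributions are themselves invariant under $s_0$.

\subsection{Small Coulomb parameters}

Put $X_0=\tau(1-t_3)(1-t_4)\bx$. From now on $X=X_0-\by$.

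\begin{proposition}\label{cross}
For $l\ge0$ there is a linear map $\Theta_l$ from characters of $GL_l$ to rational functions of $x$ and $t$, independent of $Q$ and $y$, which sends characters of degree $d$ to functions homogeneous of degree $d$ in $x$. Writing $U$ for the standard character, the expansion for small $x$ satisfies
\[
\Exp\Big(-\frac{h_2[X]}{\sD}\Big)\frac{Z_N}{\mathcal Z(Q,0)}=\sum_{l\ge0}Q^{2l}\,\Theta_l\Big(\det(U)^8\Exp(-\by\bar U)\,\mathsf F(Q,X-\sD U)\Big).
\]
\end{proposition}

\begin{proof}
Again keep the $t_i$ independent at first. Apply Lemma \ref{chamber} to the space $R$ of tuples $(\xi_1,\dots,\xi_4,I_+,I_-)$, graded by the degree in $x$. Here $I_\pm\colon\C^N\to V$, and the coordinates of $I_+$ and $I_-$ have characters $\tau\bx V$ and $\tau\bar\bx V$.

By the first fundamental theorem for $O(k)$, the generating invariants of negative degree are the pairings of $I_-$ with words in the $\xi_i$ applied to $I_-$. So $\mathcal S$ is the locus where the subspace $U_0$ generated by $I_-$ under the $\xi_i$ is isotropic. We stratify it by $l=\dim U_0$. Each stratum is induced from the parabolic subgroup fixing $U_0$, over an open subset of a linear space, and is therefore smooth.

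Put $V'=U_0^\perp/U_0$ and $k'=k-2l$. Let $\mathcal Q_l$ be the quotient by $GL(U_0)$ of the following data: four endomorphisms of $U_0$, a generating map $I_-\colon\C^N\to U_0$, and a map $\C^N\to U_0^*$. It is smooth and projective over an affine variety. The tautological bundle $U=U_0^*$ on it has degree one.

The integrand, including the Weyl factor, has exponent
\[
\mathsf T=(\mathsf s+t_4)S^2V-(1+\mathsf st_4)\Lambda^2V+\tau(1-t_4)(\bx+\bar\bx)V,
\]
apart from the masses. Substitute $V=U+V'+\bar U$. The part of positive degree is
\[
\mathsf T_+=(\mathsf s-1)(1-t_4)UV'+(\mathsf s+t_4)S^2U-(1+\mathsf st_4)\Lambda^2U+\tau(1-t_4)\bx(U+V').
\]
The part $\mathsf T_-$ of negative degree is obtained by replacing $U,\bx$ with $\bar U,\bar\bx$. The conormal directions of the stratum have negative degree. The directions along the stratum have degree zero if they come from $\mathcal Q_l\times(S^2V')^4$, and positive degree otherwise. The dual of the nilradical of the parabolic also has positive degree.

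So the stratum contributes the $O(k')$-invariant Euler characteristic, on $\mathcal Q_l\times(S^2V')^4$, of the degree zero Koszul classes multiplied by
\begin{equation}\label{strat}
t_4^{-\binom k2-Nk}\det(\bar{\mathsf T}_-)\,\Exp\big(\mathsf T_++\bar{\mathsf T}_--\by(U+V'+\bar U)\big).
\end{equation}
There is no sign, because $\mathsf T_-$ has rank $4l$. On $(S^2V')^4$ the Koszul class gives the integral $t_4^{\binom{k'}2}\nu_{k'}$. On $\mathcal Q_l$ it is the class $\mathrm{Kos}$ of the equations stating that $\xi_4$ commutes with the other $\xi_i$ and annihilates the two maps from $\C^N$. Define
\[
\Theta_l(f)=t_4^{-l^2-Nl}\,\chi\big(\mathcal Q_l,\mathrm{Kos}\otimes f(U)\big).
\]
Since $I_-$ generates, these equations force $\xi_4=0$. Hence $\Theta_l(f)$ is a Laurent polynomial in $t_4$.

By Proposition \ref{nilp}, every term can now be restricted to \eqref{CY}. Restriction commutes with expansion in $x$. Indeed, the denominator of $Z_{N,k}$ is a product of cyclotomic polynomials in monomials, none of which vanishes identically on \eqref{CY}.

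On \eqref{CY} we have
\[
\det\bar{\mathsf T}_-=t_4^{2lk'+l(l-1)+N(l+k')}\det(U)^8.
\]
So the monomial in \eqref{strat} is $t_4^{-\binom{k'}2-l^2-Nl}\det(U)^8$. We also have
\[
\mathsf T_++\bar{\mathsf T}_--\by(U+V')=(X-\sD U)V'-\frac{h_2[X-\sD U]-h_2[X]}{\sD}.
\]
Multiply by $(-Q)^k=Q^{2l}(-Q)^{k'}$ and sum over $k'$ and $l$.
\end{proof}

\subsection{Weyl invariance}

\begin{proof}[Proof of Theorem \ref{main}]
The series \eqref{Nek} is symmetric in the $y_l$. For $g\in O(k)$ we have
\[
\det(1-y^{-1}g)=(-y)^{-k}\det(g)\det(1-yg).
\]
Applying this to $y_1$ and $y_2$ shows that $Z_N$ and $Z_0$ are invariant under $s_1$. So is the perturbative factor.

We turn to $s_0$. The exponent of the perturbative factor equals
\[
\frac{\tau\bx\bar\by}{\sM}-\frac{h_2[X]-h_2[-\by]}{\sD},
\]
and $Z_0=\mathcal Z(Q,-\by)$. Proposition \ref{cross} therefore gives
\begin{equation}\label{final}
\mathsf Z_{N,n}=\frac{\Exp(\tau\bx\bar\by/\sM)}{\mathsf F(Q,-\by)}\sum_{l\ge0}Q^{2l}\,\Theta_l\Big(\det(U)^8\Exp(-\by\bar U)\,\mathsf F(Q,X-\sD U)\Big).
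\end{equation}

Grade by the total degree $\delta$ in $x$, $y$ and $U$. The maps $\Theta_l$ preserve $\delta$, and in total degree $\delta$ the reflection $s_0$ sends $Q^a$ to $Q^{\delta/2-a}$. Each factor of \eqref{final} is invariant:
\begin{itemize}
\item The two factors $\mathsf F$ are invariant by Theorem \ref{dual}.
\item The factor $Q^{2l}\det(U)^8$ has $\delta=8l$.
\item The two exponentials have $\delta=0$ and do not involve $Q$.
\end{itemize}
Apart from the first exponential, which is a power series in $x$, the expression is finite in each total degree. So the product is invariant under $s_0$.

Now let $n\le7$. The $l$th term of \eqref{final} has degree at least $(8-n)l$ in $x$, so $d\ge0$. For fixed $a$ and $d$ only finitely many $\mu$ occur in \eqref{expand}, so it suffices to bound $a$.

The Weyl group is finite, and the linear form $a$ is non-negative on the invariant set of exponents $(a,\mu,d)$ that occur. If $n\ne1$, the only invariant linear forms are the multiples of $d$. Summing $a$ over the Weyl group therefore bounds it in terms of $d$. The case $n=1$ follows from $n=2$ by removing the factor $\Exp(\tau\bx/(y_2\sM))$ and setting $y_2=0$.

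Finally, direct substitution shows that each simple reflection fixes the $\tilde x_i$.
\end{proof}

\end{document}
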